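\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts,amsthm}
\usepackage{hyperref}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{eg}[thm]{Example}

\newcommand\cO{{\mathcal O}}
\newcommand\cB{{\mathcal B}}
\newcommand\cC{{\mathcal C}}
\newcommand\cE{{\mathcal E}}
\newcommand\cH{{\mathcal H}}
\newcommand\cI{{\mathcal I}}
\newcommand\cU{{\mathcal U}}
\newcommand\bB{{\mathbb B}}
\newcommand\bC{{\mathbb C}}
\newcommand\bP{{\mathbb P}}
\newcommand\bR{{\mathbb R}}
\newcommand\ddb{i\partial\bar\partial}
\DeclareMathOperator{\Sc}{Sc}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Rational curves and positive scalar curvature]{Rational curves on complete K\"ahler manifolds of positive scalar curvature}
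\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A compact K\"ahler manifold of positive scalar curvature is covered by rational curves. We ask whether the same holds for open K\"ahler manifolds of bounded geometry and uniformly positive scalar curvature. We prove that it does, in every dimension and with an explicit bound on the area of the curves, when the manifold is polarized. This follows from a version of the Boucksom--Demailly--P\u{a}un--Peternell theorem for open manifolds.
\end{abstract}

\maketitle

\section*{Introduction}
Positive curvature on a compact complex manifold tends to produce rational curves. For scalar curvature, Yau \cite{Yau74} showed that a compact K\"ahler manifold of positive total scalar curvature has no pluricanonical forms. The passage from vanishing statements of this kind to rational curves is provided by the following theorem.

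\begin{thm}[\cite{BDPP13}]\label{bdpp}
A projective manifold is uniruled if and only if its canonical bundle is not pseudo-effective.
\end{thm}

Heier and Wong \cite{HW12} deduced that a projective manifold with a K\"ahler metric of positive total scalar curvature is uniruled. Ou \cite{Ou25} extended Theorem~\ref{bdpp}, and with it this consequence, to compact K\"ahler manifolds. Campana and P\u{a}un \cite{CP19} proved an analogue for algebraic foliations, whose leaves need not be compact but lie in a projective variety.

Here we consider open manifolds with no algebraic structure and no compact quotient. A \emph{rational curve} is the image of a non-constant holomorphic map from $\bP^1$, so it is always compact. A complex manifold is \emph{uniruled} if each of its points lies on a rational curve.

\begin{ques}\label{question}
Let $M$ be a complete K\"ahler manifold of bounded geometry whose scalar curvature is bounded below by a positive constant. Is $M$ uniruled?
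\end{ques}

To our knowledge, this has not been answered in the literature. The Riemannian hypotheses alone do not produce any homology in degree two, since $\bR^{2n}$ with a cylindrical end satisfies them for $n\geq 2$. Bend-and-break needs a compact curve to start from. Moreover, every line bundle on a Stein manifold has sections, so pseudo-effectivity is useful only together with a growth condition. We use the following notions.

\begin{defn}\label{main_defn}
Let $(M,\omega)$ be a connected K\"ahler manifold of dimension $n$ with Riemannian scalar curvature $\Sc$. Let $\omega_0$ be the Euclidean form on the unit ball $\bB\subset\bC^n$.
\begin{enumerate}
\item $M$ has \emph{uniform charts} if there is a constant $C$ such that every $x\in M$ admits an injective holomorphic map $\kappa_x\colon\bB\to M$ with $\kappa_x(0)=x$ and $C^{-1}\omega_0\leq\kappa_x^*\omega\leq C\omega_0$.
\item A \emph{polarization} is a holomorphic line bundle $L$ with a smooth Hermitian metric whose curvature form $\theta=i\Theta(L)$ satisfies $C^{-1}\omega\leq\theta\leq C\omega$ for some $C$. We put $\Lambda=\sup_M\tr_\omega\theta$.
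\item The \emph{integrable pseudo-effective threshold} $\tau(M,L)$ is the infimum of the ratios $\ell/m$ of positive integers for which there is a non-zero $s\in H^0(M,mK_M+\ell L)$ with
\[\int_M|s|^{2/m}\,dV<\infty.\]
\item \emph{Perelman's invariant} is
\[\lambda(M)=\inf\Big\{\int_M\big(4|\nabla\xi|^2+\Sc\cdot\xi^2\big)\,dV\ :\ \xi\in C_c^\infty(M),\ \int_M\xi^2\,dV=1\Big\}.\]
\end{enumerate}
\end{defn}

A complete K\"ahler manifold of bounded geometry (positive injectivity radius, and curvature bounded together with its derivatives) has uniform charts \cite[Theorem 9]{WY20}. Condition (1) is weaker, as it depends only on the bi-Lipschitz class of $\omega$. Note also that $\lambda(M)\geq\inf\Sc+4\lambda_0(M)$, where $\lambda_0(M)\geq0$ is the bottom of the spectrum of $-\Delta$.

Our main result answers Question~\ref{question} for polarized manifolds.

\begin{thm}\label{main}
Let $(M,\omega)$ be a connected K\"ahler manifold of dimension $n$ with uniform charts, a polarization, and scalar curvature bounded below. Suppose that $\lambda(M)>0$, which holds in particular if $\inf\Sc>0$. Then every point of $M$ lies on a rational curve $R$ with
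\[\int_R\theta\leq\frac{4\pi(n+1)\Lambda}{\lambda(M)}.\]
\end{thm}

\begin{cor}\label{periods}
Let $(M,\omega)$ be a connected K\"ahler manifold of dimension $n$ with uniform charts and scalar curvature bounded below. Suppose that the periods of $\omega$ on $\pi_2(M)$ form a discrete subgroup of $\bR$. If $\lambda(M)>0$, then every point of $M$ lies on a rational curve of area at most $4\pi n(n+1)/\lambda(M)$. In particular, if $M$ is not uniruled, then $\inf\Sc\leq-4\lambda_0(M)$.
\end{cor}

Lines in $\bP^n$ attain this area bound. Uniform charts cannot be replaced by completeness and bounded curvature (Example~\ref{cusp}). Our proof does need a polarization on $M$ or on a covering of $M$; without one, we do not settle Question~\ref{question}.

Theorem~\ref{main} is derived from the following version of Theorem~\ref{bdpp}, which involves no assumption on the curvature of $\omega$.

\begin{thm}\label{threshold}
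Let $(M,\omega)$ be a connected K\"ahler manifold of dimension $n$ with uniform charts and a polarization $L$.
\begin{enumerate}
\item There is a connected projective submanifold $V\subset M$, possibly a point, such that $\tau(M,L)=\tau(V,L|_V)$.
\item $M$ is uniruled if and only if $\tau(M,L)>0$. In that case every point lies on a rational curve $R$ with $L\cdot R\leq(n+1)/\tau(M,L)$.
\end{enumerate}
\end{thm}

Di Cerbo \cite{DiC17} proved that, for each $\varepsilon>0$, the pseudo-effective thresholds of polarized projective manifolds of a given dimension take finitely many values in $[\varepsilon,\infty)$. By (1), the same holds for the numbers $\tau(M,L)$. In particular, they satisfy the ascending chain condition in each dimension.

Our last application concerns laminations. For foliations by surfaces, positive average curvature forces spherical leaves, by a theorem of Connes which Ghys extended to harmonic measures \cite{Ghy88}. We obtain a higher-dimensional version. Here all objects are smooth along the leaves, with leafwise derivatives continuous on the total space.

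\begin{cor}\label{lamination}
Let $X$ be a compact lamination by complex manifolds, with a leafwise K\"ahler metric and a leafwise holomorphic Hermitian line bundle of positive curvature. Let $\mu$ be a harmonic probability measure on $X$. If $\int_X\Sc\,d\mu>0$, then the union of the uniruled leaves is not $\mu$-null.
\end{cor}

To prove Theorem~\ref{threshold}, we first isolate a maximal compact subvariety $V$ through a very general point. When $M$ is open, one fixed power of $L$ carries semipositive metrics with poles of arbitrarily high order along $V$ and no other poles nearby. We then show that this property survives each time we add $K_M$, so that $K_M$ can be added as often as the geometry of $V$ allows.

Several ingredients are adapted from earlier work. The subvariety $V$ is a fibre of Campana's $\Gamma$-reduction \cite{Cam94}. Infinite-dimensional spaces of $L^2$ sections were used on coverings of compact manifolds in \cite{Gro91,Kol95,Tak03}. Adding one copy of the canonical bundle at a time is the method of Siu \cite{Siu98} and P\u{a}un \cite{Pau07} for invariance of plurigenera; see also Tsuji's iteration of Bergman kernels \cite{Tsu10} and the $L^{2/m}$ extension theorem of \cite{BP10}. Those extension arguments take place on a bounded Stein domain or over one. What replaces that domain here is Proposition~\ref{step}.

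Section 1 collects the results that we quote and some consequences of uniform charts. Section 2 constructs $V$, and Section 3 produces global sections from sections defined near $V$. Theorem~\ref{threshold} is proved in Section 4, and the statements on scalar curvature in Section 5.

\section{Preliminaries}
Until the end of Section 4, $(M,\omega)$ is a connected K\"ahler manifold of dimension $n$ with uniform charts and a polarization $L$. The compact sets $\kappa_x(\frac12\overline{\bB})$ have uniformly bounded diameter, and each contains a metric ball of fixed radius about $x$. Hence $\omega$ is complete. We write $K=K_M$, and give $mK+\ell L$ the metric induced by $\omega$ and the metric of $L$. Integrals of functions are taken with respect to $dV$. Our conventions are $\Delta=2\tr_\omega\ddb$ and $\Sc=2\tr_\omega\Ric$.

\subsection{Weights}
Let $G$ be a line bundle with a smooth Hermitian metric. A \emph{weight} on $G$ is a quasi-plurisubharmonic function $u\not\equiv-\infty$ with $i\Theta(G)+\ddb u\geq0$. An example is $\log\sum|s_j|^2$, for a non-zero locally uniformly convergent sum with $s_j\in H^0(M,G)$. We put
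\[\cH(u)=\Big\{s\in H^0(M,K+G)\ :\ \int_M|s|^2e^{-u}<\infty\Big\}.\]
We need the following special case of Demailly's $L^2$ estimate on complete K\"ahler manifolds.

\begin{thm}[{\cite[Th\'eor\`eme 5.1]{Dem82}}]\label{dbar}
Let $u$ be a weight on $G$, let $\chi$ be a real smooth function with compact support, and let $\sigma$ be a holomorphic section of $K+G$ near $\operatorname{supp}\chi$ with $|\sigma|^2e^{-u}$ integrable on $\operatorname{supp}d\chi$. Suppose that
\[i\Theta(G)+\ddb u\geq c\,i\partial\chi\wedge\bar\partial\chi\]
for some $c>0$. Then there is a section $v$ of $K+G$ with $\bar\partial v=\bar\partial(\chi\sigma)$ and
\[\int_M|v|^2e^{-u}\leq\frac1c\int_{\operatorname{supp}d\chi}|\sigma|^2e^{-u}.\]
\end{thm}

\subsection{Rational curves on projective manifolds}
Let $V$ be a connected projective manifold of dimension $d$ and $L$ an ample line bundle on $V$. The integrability condition in Definition~\ref{main_defn} is then automatic, and
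\[\tau(V,L)=\inf\{t>0\ :\ K_V+tL\text{ is pseudo-effective}\}.\]
If $V$ is a point, then $\tau(V,L)=0$.

\begin{thm}\label{projective_facts}
Let $V$ and $L$ be as above.
\begin{enumerate}
\item \textnormal{(\cite[Theorem 0.2]{BDPP13})} A line bundle on $V$ which is not pseudo-effective has negative degree on a family of generically irreducible curves covering $V$.
\item \textnormal{(\cite{MM86,JLR25})} Let $\Gamma\subset V$ be an irreducible curve with $K_V\cdot\Gamma<0$. Then every point of $\Gamma$ lies on a rational curve $R$ with
\[L\cdot R\leq(d+1)\frac{L\cdot\Gamma}{-K_V\cdot\Gamma}.\]
\end{enumerate}
\end{thm}

Miyaoka and Mori proved (2) with $2d$ in place of $d+1$. The improvement in \cite{JLR25} affects only the constants in our results.

\begin{cor}\label{projective_case}
If $\tau=\tau(V,L)>0$, then a general point of $V$ lies on a rational curve $R$ with $L\cdot R\leq(d+1)/\tau$.
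\end{cor}
\begin{proof}
Choose a rational number $t\in(0,\tau)$ so that every integer smaller than $(d+1)/t$ is at most $(d+1)/\tau$. Since $K_V+tL$ is not pseudo-effective, a general point lies on an irreducible curve $\Gamma$ with $-K_V\cdot\Gamma>tL\cdot\Gamma$. Now apply Theorem~\ref{projective_facts}(2).
\end{proof}

\subsection{Families of compact subvarieties}
We use the following facts on the Barlet space $\cC_k(M)$ of compact $k$-cycles, for $k\geq1$; see \cite{BM19,Lie78}. It is a reduced complex space with countably many irreducible components, and the reduced irreducible cycles form a Zariski open subset. As $\omega$ is closed, volume is locally constant on $\cC_k(M)$. The cycles of volume at most a given number and with support in a given compact set form a compact subset.

By a \emph{family} we mean an irreducible closed analytic subset $T\subset\cC_k(M)$ whose subset $T^\circ$ of reduced irreducible cycles is non-empty. We write $Z_t$ for the support of $t\in T$. The graph
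\[\cU_T=\{(t,x)\in T\times M\ :\ x\in Z_t\}\]
is an irreducible analytic set, and the projection $p_T\colon\cU_T\to T$ is proper. Let $e_T\colon\cU_T\to M$ be the other projection.

\begin{lem}\label{proper}
For every family $T$, the map $e_T$ is proper. Its image is therefore either $M$ or an analytic subset of measure zero.
\end{lem}
\begin{proof}
The members of $T$ have the same volume. Their supports are connected, being limits of irreducible ones. By Lelong's inequality in the charts $\kappa_x$, there are $r,c>0$ such that $Z_t\cap B(x,r)$ has volume at least $c$ whenever $x\in Z_t$. Thus the diameters of the $Z_t$ are bounded. Since $M$ is complete, the members which meet a given compact set all lie in a larger compact set, and so they form a compact subset of $T$. This proves properness. The second assertion follows from Remmert's theorem.
\end{proof}

\begin{lem}\label{spread}
Fix $\delta>0$. If the union of the rational curves $R\subset M$ with $L\cdot R\leq\delta$ is not a null set, then it is all of $M$.
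\end{lem}
\begin{proof}
Take the analytic Zariski closure in $\cC_1(M)$ of the set of these curves. It has countably many irreducible components, and the curves in question are Zariski dense in each. By Lemma~\ref{proper}, $e_T$ is surjective for one such component $T$.

Over a dense Zariski open subset of $T$, the normalization of $\cU_T$ is a smooth family whose fibres are the normalizations of the $Z_t$. Their genus is constant, hence zero. Every component of a limit of rational curves is rational. So all components of all members of $T$ are rational curves, of degree at most $\delta$, and they cover $M$.
\end{proof}

\subsection{Bergman functions}
\begin{lem}\label{frames}
There is a constant $C$ such that, for each $x$, the bundle $L$ has a holomorphic frame $e_x$ on $\kappa_x(\frac12\bB)$ with $C^{-1}\leq|e_x|\leq C$. Consequently, for $m,\ell\geq1$ there is a constant $C_{m,\ell}$ such that
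\begin{equation}\label{mean}
|s(x)|^{2/m}\leq C_{m,\ell}\int_{\kappa_x(\frac12\bB)}|s|^{2/m}
\end{equation}
for all $x\in M$ and $s\in H^0(M,mK+\ell L)$.
\end{lem}
\begin{proof}
The closed form $\kappa_x^*\theta$ has uniformly bounded coefficients. The radial homotopy formula gives a real primitive $\alpha$ with the same property, and $\bar\partial\alpha^{0,1}=0$. By the $L^2$ estimate on the ball and interior estimates, $\alpha^{0,1}=\bar\partial\beta$ with $\beta$ uniformly bounded on $\frac12\bB$. Then $\kappa_x^*\theta=\ddb(2\operatorname{Im}\beta)$, so $L$ has a holomorphic frame of norm $e^{-\operatorname{Im}\beta}$. In this frame, \eqref{mean} follows from the mean value inequality for $|f|^{2/m}$ with $f$ holomorphic.
\end{proof}

For a closed space $H'$ of square integrable holomorphic sections of a line bundle, with orthonormal basis $(s_j)$, we write
\[B_{H'}(x)=\sum_j|s_j(x)|^2=\sup_{s\in H',\ \|s\|\leq1}|s(x)|^2.\]

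\begin{lem}\label{bergman}
There are positive integers $k$ and $a_0$ such that the Hilbert space $H$ of square integrable holomorphic sections of $K+kL$ has the following properties.
\begin{enumerate}
\item $B_H$ is bounded above and below by positive constants.
\item For every closed subspace $H'\neq0$, the function $\log(B_{H'}/B_H)$ is a weight on $a_0L$.
\item If $H'\subset H$ is closed and of finite codimension, then the common zero set of $H'$ is compact.
\end{enumerate}
\end{lem}
\begin{proof}
Fix a cut-off function $0\leq\chi\leq1$ supported in $\frac12\bB$ and equal to $1$ near $0$. In the coordinate $z$ given by $\kappa_x$, put $u=n\chi\log|z|^2$, and extend it by zero. For $k$ large and independent of $x$, we have $k\theta+\ddb u\geq i\partial\chi\wedge\bar\partial\chi$. Apply Theorem~\ref{dbar} to $\sigma=dz_1\wedge\dots\wedge dz_n\otimes e_x^k$. The solution $v$ is holomorphic near $x$, and it vanishes at $x$ because $|z|^{-2n}$ is not locally integrable. Hence $\chi\sigma-v\in H$ has uniformly bounded norm and takes the value $\sigma(x)$ at $x$. This gives the lower bound in (1). The upper bound is \eqref{mean}.

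In the frame $\sigma$, an orthonormal basis of $H$ defines a holomorphic map $f\colon\frac12\bB\to\ell^2$. By (1), $\|f\|$ is uniformly bounded above and below. Cauchy's estimate then gives $\ddb\log\|f\|^2\leq a_0\theta$ at $x$, with $a_0$ independent of $x$. The form on the left does not depend on the frame, so this inequality holds everywhere. Locally $\log(B_{H'}/B_H)$ is a plurisubharmonic function minus $\log\|f\|^2$, and (2) follows.

For (3), write $B_H=B_{H'}+B_{H''}$, where $H''$ is the orthogonal complement of $H'$. By \eqref{mean}, the pointwise norm of each element of $H$ tends to zero at infinity. Since $H''$ is finite-dimensional, so does $B_{H''}$. By (1), $B_{H'}>0$ outside a compact set.
\end{proof}

\section{Maximal compact subvarieties}
Call a connected compact submanifold $V\subset M$ \emph{saturated} if every compact irreducible subvariety of $M$ that meets $V$ is contained in $V$. The next proposition is the part of Campana's construction \cite{Cam94} that we need. We include a proof in our setting.

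\begin{prop}\label{tube}
Suppose that $M$ is not compact. Then there are an open set $U\subset M$ and a proper holomorphic submersion $p\colon U\to\bB^q$ onto the unit ball of $\bC^q$, with $q\geq1$ and with connected fibres $V_b=p^{-1}(b)$, such that $V_b$ is saturated for $b=0$ and for almost every $b$.
\end{prop}
\begin{proof}
It is enough to obtain saturation for almost every $b$, since we can then recentre the ball.

Consider those irreducible components $T$ of the spaces $\cC_k(M)$ which are families and for which $e_T$ is not surjective. Let $M^*$ be the complement of the union of the images of these maps $e_T$. It has full measure by Lemma~\ref{proper}. Let $d<n$ be the largest dimension of a compact irreducible subvariety meeting $M^*$. If $d=0$, then every point of $M^*$ is saturated, and we take for $p$ a coordinate chart.

Suppose that $d>0$. By the definition of $M^*$, there is a family $T\subset\cC_d(M)$ with $e=e_T$ surjective. Write $p=p_T$. Call $t\in T^\circ$ \emph{good} if $Z_t$ meets $M^*$.

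No compact irreducible subvariety $S\subset T$ of positive dimension contains a good point. Otherwise $S$ is a family, and $e(\cU_S)$ is a compact irreducible subvariety which meets $M^*$. It contains infinitely many distinct irreducible subvarieties of dimension $d$, so its dimension exceeds $d$, contrary to the choice of $d$. Since $e$ and $p$ are proper, we deduce:
\begin{itemize}
\item[$(*)$] If $t$ is good and $Y\subset M$ is a compact analytic set, then every irreducible component of $e^{-1}(Y)$ that meets $p^{-1}(t)$ is contained in $p^{-1}(t)$.
\end{itemize}

The smooth points of $p^{-1}(T^\circ)$ at which $e$ is a submersion form a non-empty open set. Its image is open, so we can choose such a point $(t,x)$ with $x\in M^*$. Then $t$ is good. By $(*)$ with $Y=\{x\}$, the point $(t,x)$ is isolated in $e^{-1}(x)$. Thus $\dim\cU_T=n$, and $e$ is a local isomorphism at $(t,x)$.

By $(*)$ with $Y=Z_t$, the set $p^{-1}(t)$ is open and closed in $e^{-1}(Z_t)$. As $e$ is proper, there are a connected open neighbourhood $W$ of $Z_t$ and an open and closed subset $W'\subset e^{-1}(W)$ such that $W'\cap e^{-1}(Z_t)=p^{-1}(t)$. The proper map $W'\to W$ has one-point fibres over $Z_t$, so it is finite after shrinking $W$. The space $W'$ is reduced of pure dimension $n$, and the only point over $x$ is unramified. Hence the map has degree one. Since $W$ is smooth, it is an isomorphism.

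Choose a neighbourhood $T'\subset T^\circ$ of $t$ with $p^{-1}(T')\subset W'$, and identify $p^{-1}(T')$ with an open subset of $M$. By generic smoothness, the smooth locus of $T'$ contains a ball $\bB^q$, with $q=n-d$, over which $p$ is a submersion. Put $U=p^{-1}(\bB^q)$. By Fubini's theorem, almost every $b\in\bB^q$ is good. Let $b$ be good, and let $Y$ be a compact irreducible subvariety meeting $V_b$. By $(*)$, a non-empty open subset of $Y$ lies in $V_b$. Therefore $Y\subset V_b$.
\end{proof}

\section{From local to global pluricanonical forms}
In this section $M$ is not compact and $p=(p_1,\dots,p_q)\colon U\to\bB^q$ is as in Proposition~\ref{tube}. We put $V=V_0$ and let $\cI\subset\cO_M$ be its ideal sheaf, which is generated on $U$ by $p_1,\dots,p_q$. The compact sets $\{|p|\leq r\}\subset U$, for $0<r<1$, form a basis of neighbourhoods of $V$. Our goal is Theorem~\ref{extension}.

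\subsection{Separating weights}
\begin{defn}\label{separating}
A weight $u$ on $G$ is \emph{separating} if, for every $N\geq1$, there are a weight $u'\leq u$ on $G$ and an open neighbourhood $U'\subset U$ of $V$ such that
\begin{enumerate}
\item $u'\leq u+N\log|p|^2+O(1)$ on $U'$, and
\item $u'\geq u-O(1)$ on each compact subset of $U'\setminus V$.
\end{enumerate}
The neighbourhood and the constants may depend on $N$.
\end{defn}

A separating weight on $G$ is also a separating weight on $G+\ell L$ for every $\ell\geq0$.

\begin{lem}\label{start}
The function $0$ is a separating weight on $a_0L$.
\end{lem}
\begin{proof}
Let $H$ be as in Lemma~\ref{bergman}, and let $H_N$ be the kernel of
\[H\longrightarrow H^0\big(M,\cO(K+kL)\otimes\cO_M/\cI^N\big).\]
The target is finite-dimensional because $V$ is compact. So $H_N$ is closed and of finite codimension, and its common zero set $Z$ is compact. In particular $H_N\neq0$. Since $V$ is saturated, $Z$ coincides with $V$ in a neighbourhood of $V$. Thus the weight $u'=\log(B_{H_N}/B_H)\leq0$ satisfies condition (2).

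The elements of the unit ball of $H_N$ are uniformly bounded and vanish to order $N$ along $V$. The Schwarz lemma gives $B_{H_N}\leq C|p|^{2N}$ near $V$, which is condition (1).
\end{proof}

\begin{lem}\label{jets}
Let $u$ be a separating weight on $G$. Let $\sigma$ be a holomorphic section of $K+G$ near $V$ such that $|\sigma|^2e^{-u}$ is locally integrable. Then for every $N\geq1$ there is $s\in\cH(u)$ with $s\equiv\sigma$ modulo $\cI^N$.
\end{lem}
\begin{proof}
Take $u'$ and $U'$ from Definition~\ref{separating} for the integer $N+q+1$. Choose $r>0$ so that $\{|p|\leq2r\}$ is compact and lies in $U'$ and in the domain of $\sigma$. On $U$ consider the weight
\[w=u+(N+q)\log|p|^2+|p|^2-C.\]
For $C$ large we have $w\leq u$ on $U$ and, by condition (2), $w\leq u'$ on $\{r\leq|p|\leq2r\}$. Hence
\[\hat u=\begin{cases}\max(w,u')&\text{on }\{|p|<2r\},\\ u'&\text{elsewhere}\end{cases}\]
is a weight on $G$ over $M$, and $\hat u\leq u$. By condition (1), $\hat u=w$ on $\{|p|<\rho\}$ for some $0<\rho<r$. On this smaller set we therefore have
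\[i\Theta(G)+\ddb\hat u\geq\ddb|p|^2.\]

Let $\chi$ be the pullback by $p$ of a cut-off function which equals $1$ near $0$ and is supported in the open ball of radius $\rho$. Then $i\partial\chi\wedge\bar\partial\chi$ is bounded by a multiple of $\ddb|p|^2$, and $\hat u=u+O(1)$ on $\operatorname{supp}d\chi$. Theorem~\ref{dbar} gives $v$ with $\bar\partial v=\bar\partial(\chi\sigma)$ and $\int_M|v|^2e^{-\hat u}<\infty$. Since $\hat u\leq u$, the section $s=\chi\sigma-v$ belongs to $\cH(u)$.

Near $V$, the section $v$ is holomorphic and $u$ is bounded above. So $|v|^2|p|^{-2(N+q)}$ is integrable there. As $V$ is smooth of codimension $q$, this forces $v\equiv0$ modulo $\cI^N$.
\end{proof}

\subsection{Adding the canonical bundle}
The next proposition passes from $G$ to $K+G$ without adding any multiple of $L$.

\begin{prop}\label{step}
Let $u$ be a separating weight on $G$. Let $\sigma_1,\dots,\sigma_\nu$ be holomorphic sections of $K+G$ on a connected neighbourhood of $V$, not all zero, such that each $|\sigma_i|^2e^{-u}$ is locally integrable. Then there is a separating weight $u^+$ on $K+G$ such that
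\begin{enumerate}
\item $\int_Me^{u^+-u}<\infty$,
\item $u^+\geq\log\sum_i|\sigma_i|^2-O(1)$ near $V$, and
\item $u^+\geq\log|s|^2$ on $M$ for some non-zero $s\in H^0(M,K+G)$.
\end{enumerate}
\end{prop}
\begin{proof}
Put $\cE=\cO(K+G)$ and let $\cB\subset\cE$ be the subsheaf generated by $\cH(u)$. By the strong Noetherian property, $\cB$ is coherent, and finitely many sections $s_1,\dots,s_r\in\cH(u)$ generate it near the compact set $Q=\{|p|\leq\frac12\}$. Put $F_0=\sum_j|s_j|^2$.

Let $y\in V$. Lemma~\ref{jets} shows that $\sigma_i\in\cB_y+\cI_y^N\cE_y$ for every $N$. By Krull's intersection theorem, $\sigma_i\in\cB_y$. Therefore
\begin{equation}\label{dominate}
\sum_i|\sigma_i|^2\leq CF_0\quad\text{near }V.
\end{equation}
In particular $F_0\not\equiv0$.

Fix $N\geq1$. By the Artin--Rees lemma, for each $y\in V$ the inclusion
\[\cB\cap\cI^{N'}\cE\subset\cI^{N+1}\cB\]
holds at $y$ for some $N'$. By coherence it holds near $y$, so by compactness one $N'$ works along all of $V$. For each multi-index $\alpha$ with $|\alpha|=N$ and each $j$, Lemma~\ref{jets} gives $t_{\alpha,j}\in\cH(u)$ with
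\[t_{\alpha,j}\equiv p^\alpha s_j\quad\text{modulo }\cI^{N'}.\]
Both sides are sections of $\cB$ over $U$. Hence their difference lies in $\cI^{N+1}\cB$ along $V$. By Nakayama's lemma, the $t_{\alpha,j}$ generate $\cI^N\cB$ near $V$. Thus $F_N=\sum_{\alpha,j}|t_{\alpha,j}|^2$ satisfies
\begin{equation}\label{compare}
C_N^{-1}|p|^{2N}F_0\leq F_N\leq C_N|p|^{2N}F_0
\end{equation}
on a neighbourhood of $V$ depending on $N$. After enlarging $C_N$, we also have $F_N\leq C_NF_0$ on $Q$, because the $s_j$ generate $\cB$ there.

Put $\varepsilon_0=1$ and choose $\varepsilon_N>0$ for $N\geq1$ so that
\[\sum_{N\geq1}\varepsilon_NC_N<\infty\qquad\text{and}\qquad\sum_{N\geq0}\varepsilon_N\int_MF_Ne^{-u}<\infty.\]
Since $u$ is locally bounded above, the second condition and the mean value inequality show that $\sum\varepsilon_NF_N$ converges locally uniformly on $M$. So
\[u^+=\log\sum_{N\geq0}\varepsilon_NF_N\]
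is a weight on $K+G$ which satisfies (1) and (3). Property (2) follows from \eqref{dominate}. By the first condition, $u^+=\log F_0+O(1)$ on $Q$. In view of \eqref{compare}, the weights $\log(\varepsilon_NF_N)\leq u^+$ show that $u^+$ is separating.
\end{proof}

\begin{thm}\label{extension}
Let $m$ and $\ell$ be positive integers. If $H^0(U,mK+\ell L)\neq0$, then $\tau(M,L)\leq\ell/m$.
\end{thm}
\begin{proof}
Fix a non-zero $\sigma\in H^0(U,mK+\ell L)$. For an integer $a\geq a_0$ and $j\geq0$, put
\[G_j=jK+\big(a+\lceil j\ell/m\rceil\big)L.\]
Then $G_{j+m}=G_j+mK+\ell L$. Since $L$ is $p$-ample, we can fix $a$ so that each of $G_0,\dots,G_{m-1}$ is generated near $V$ by finitely many sections defined near $V$.

We construct separating weights $u_j$ on $G_j$, starting from $u_0=0$ (Lemma~\ref{start}), such that
\begin{equation}\label{induction}
u_j\geq\lfloor j/m\rfloor\log|\sigma|^2-O(1)\quad\text{near }V.
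\end{equation}
The neighbourhood and the constant may depend on $j$. Suppose that $u_j$ is given. The bundle $G_{j+1}-K$ differs from $G_j$ by a non-negative multiple of $L$, so $u_j$ is a separating weight on it. Write $j+1=hm+r$ with $0\leq r<m$, and let $g_1,\dots,g_\nu$ generate $G_r$ near $V$. The products $\sigma^hg_i$ are sections of $G_{j+1}$. Since $h\geq\lfloor j/m\rfloor$, the functions $|\sigma^hg_i|^2e^{-u_j}$ are essentially bounded near $V$. Proposition~\ref{step} now gives a separating weight $u_{j+1}$ on $G_{j+1}$ which satisfies \eqref{induction}, together with
\[\int_Me^{u_{j+1}-u_j}<\infty.\]

Let $j\geq1$. By Proposition~\ref{step}(3), there is a non-zero $s\in H^0(M,G_j)$ with $|s|^2\leq e^{u_j}$. H\"older's inequality gives
\[\int_M|s|^{2/j}\leq\int_M\prod_{i=0}^{j-1}e^{(u_{i+1}-u_i)/j}\leq\prod_{i=0}^{j-1}\Big(\int_Me^{u_{i+1}-u_i}\Big)^{1/j}<\infty.\]
Therefore $\tau(M,L)\leq(a+\lceil j\ell/m\rceil)/j$. Let $j\to\infty$.
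\end{proof}

\section{Proof of the theorem on thresholds}
\begin{proof}[Proof of Theorem~\ref{threshold}]
If $M$ is compact, then it is projective by Kodaira's theorem. We take $V=M$ and apply Theorem~\ref{bdpp}, Corollary~\ref{projective_case} and Lemma~\ref{spread}.

Suppose that $M$ is not compact, and take $p\colon U\to\bB^q$ from Proposition~\ref{tube}. A non-zero section on $M$ restricts to a non-zero section on $U$. Together with Theorem~\ref{extension}, this gives
\[\tau(M,L)=\inf\{\ell/m\ :\ m,\ell\geq1,\ H^0(U,mK+\ell L)\neq0\}.\]
The fibres $V_b$ are projective, and $K|_{V_b}\cong K_{V_b}$ by adjunction. Each sheaf $p_*\cO(mK+\ell L)$ is coherent and torsion free on the Stein manifold $\bB^q$. By Cartan's Theorem A and Grauert's base change theorem, for $b$ outside a countable union of proper analytic subsets we have
\[H^0(U,mK+\ell L)\neq0\iff H^0(V_b,mK_{V_b}+\ell L|_{V_b})\neq0\]
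for all $m$ and $\ell$. Hence, for almost every $b$, the fibre $V_b$ is saturated and
\begin{equation}\label{equality}
\tau(M,L)=\tau(V_b,L|_{V_b}).
\end{equation}
This proves (1).

If $M$ is uniruled, then so is every saturated fibre. By Theorem~\ref{bdpp} and \eqref{equality}, $\tau(M,L)>0$.

Conversely, suppose that $\tau=\tau(M,L)>0$. By \eqref{equality} and Corollary~\ref{projective_case}, for almost every $b$ a general point of $V_b$ lies on a rational curve of degree at most $(n+1)/\tau$. By Fubini's theorem, the union of these curves is not a null set. Lemma~\ref{spread} completes the proof of (2).
\end{proof}

\section{Proof of the theorem on scalar curvature}
Let $s$ be a non-zero section of $mK+\ell L$, and put $t=\ell/m$ and $f=|s|^{1/m}$. Away from the zeros of $s$ we have $\ddb\log|s|^2=m\Ric-\ell\theta$. Taking the trace gives
\begin{equation}\label{bochner}
\Delta\log f^2=W,\qquad\text{where }W=\Sc-2t\tr_\omega\theta\geq\Sc-2t\Lambda.
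\end{equation}

\begin{proof}[Proof of Theorem~\ref{main}]
We claim that $\lambda(M)\leq2\Lambda\,\tau(M,L)$. Since $\int_R\theta=2\pi\,L\cdot R$, the theorem then follows from Theorem~\ref{threshold}(2).

Take $s$ as above with $f\in L^2(M)$. We must show that $\lambda(M)\leq2t\Lambda$. By \eqref{bochner},
\[f\Delta f=|\nabla f|^2+\tfrac12Wf^2\quad\text{on }\{f>0\}.\]
Let $\eta$ be a compactly supported Lipschitz function with $0\leq\eta\leq1$, and let $f_\delta=\max(f-\delta,0)$ for $\delta>0$. Integrating $\eta^2f_\delta\Delta f$ by parts gives
\[\int_{\{f>\delta\}}\eta^2\Big(1+\frac{f_\delta}{f}\Big)|\nabla f|^2+2\int_M\eta f_\delta\langle\nabla\eta,\nabla f\rangle+\frac12\int_MW\eta^2ff_\delta=0.\]
By the Cauchy--Schwarz inequality, the first integral stays bounded as $\delta\to0$. So $\xi=\eta f$ is a compactly supported function in $W^{1,2}$, and we can pass to the limit. The limiting identity can be written as
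\begin{equation}\label{energy}
\int_M\big(4|\nabla\xi|^2+W\xi^2\big)=4\int_Mf\langle\nabla\eta,\nabla\xi\rangle.
\end{equation}

As $M$ is complete, we can let $\eta$ increase to $1$ with $\sup|\nabla\eta|\to0$. Since $W$ is bounded below and $f\in L^2$, identity \eqref{energy} shows that $\|\nabla\xi\|_2$ remains bounded. Its right-hand side therefore tends to zero. Thus
\[\lambda(M)\|\xi\|_2^2\leq\int_M\big(4|\nabla\xi|^2+\Sc\cdot\xi^2\big)\leq2t\Lambda\|\xi\|_2^2+o(1).\]
Since $\|\xi\|_2\to\|f\|_2>0$, the claim follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{periods}]
Let $(\widetilde M,\widetilde\omega)$ be the universal cover, which also has uniform charts. We have $\lambda(\widetilde M)\geq\lambda(M)$. Indeed, if $\widetilde\xi$ is a test function on $\widetilde M$, then $\xi(x)=\big(\sum_{\widetilde x\mapsto x}\widetilde\xi(\widetilde x)^2\big)^{1/2}$ has the same $L^2$ norm and the same scalar curvature term, and its Dirichlet integral is no larger.

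By the Hurewicz theorem and the hypothesis on periods, $c[\widetilde\omega]/2\pi$ is an integral class for some $c>0$. So there is a Hermitian line bundle with a unitary connection whose curvature form is $\theta=c\widetilde\omega$. As $\theta$ has type $(1,1)$, the bundle is holomorphic. It is a polarization with $\Lambda=nc$. By Theorem~\ref{main}, every point of $\widetilde M$ lies on a rational curve of area at most $4\pi n(n+1)/\lambda(M)$, and we project these curves to $M$. The last assertion follows from $\lambda(M)\geq\inf\Sc+4\lambda_0(M)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{lamination}]
Since $X$ is compact, every leaf has uniform charts, a polarization and bounded curvature. In particular, it is stochastically complete. Let $P_r=e^{r\Delta}$ be the leafwise heat semigroup. A harmonic measure is invariant under $P_r$, and in each flow box it disintegrates into measures that are absolutely continuous on the plaques \cite{Gar83,Can03}. Put
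\[\Phi=\limsup_{T\to\infty}\frac1T\int_0^TP_r\Sc\,dr,\]
where $T$ runs through the integers. By invariance and Fatou's lemma, $\int_X\Sc\,d\mu\leq\int_X\Phi\,d\mu$. It therefore suffices to prove that $\Phi\leq0$ almost everywhere on each leaf $M$ which is not uniruled.

On such a leaf, Theorem~\ref{threshold} provides non-zero sections $s$ with $f\in L^2$ and $t$ arbitrarily small. By \eqref{mean}, $u=\log f^2$ is bounded above. Let $x_r$ be the diffusion with generator $\Delta$, started at a point $x$ where $s(x)\neq0$. The zero set of $s$ is polar, so the diffusion almost surely avoids it. By \eqref{bochner}, the process $u(x_T)-\int_0^TW(x_r)\,dr$ is a local martingale. It is bounded above on bounded time intervals, and hence is a submartingale. Taking expectations, we obtain
\[\frac1T\int_0^TP_r\Sc(x)\,dr\leq2t\Lambda+\frac{\sup u-u(x)}{T}.\]
Thus $\Phi\leq2t\Lambda$ outside the zero set of $s$. Letting $t\to0$ along a sequence finishes the proof.
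\end{proof}

Finally, we show that Theorem~\ref{main} fails if the metric is allowed to collapse at infinity.

\begin{eg}\label{cusp}
Let $n\geq3$. On $\bC^n$ put $\rho=\log|z|^2$, and define a smooth function $x$ with values in $[0,1)$ by
\[|z|^2=\frac{x}{1-x}\,e^{1/(1-x)}.\]
Then $dx/d\rho=\varphi(x)$, where $\varphi(x)=x(1-x)^2$. Let $\omega=\ddb F(\rho)$, where $F'=x$. This is an exact K\"ahler form on $\bC^n$, so it is the curvature form of a metric on the trivial line bundle. It is complete because $\int^1dx/\sqrt{\varphi}=\infty$. Its curvature is bounded, since its components in a radial unitary frame are constant multiples of $\varphi''$, $(\varphi/x)'$ and $(x-\varphi)/x^2$. The scalar curvature is given by
\[\frac12\Sc=\frac{n(n-1)}{x}-\frac{(x^{n-1}\varphi)''}{x^{n-1}}=(n+1)\big(2n-(n+2)x\big)>(n+1)(n-2).\]
So $\inf\Sc>0$, although $\bC^n$ contains no compact curve.
\end{eg}

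\end{document}
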